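\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Minimal cubature on real convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the convex bodies in $\RR^d$, $d\geq 2$, on which the dimension bound for the number of nodes of a cubature formula can be asymptotically sharp: they are the parallelograms and the centrally symmetric hexagons. We also show that no convex body carries Gaussian cubature formulas of arbitrarily high degree. The proofs rest on extremal inscribed ellipses.
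\end{abstract}

\maketitle

\section{Introduction}

A \emph{weight} on a convex body $K\subset\RR^d$ is an integrable function $w$ that has a positive lower bound on each compact subset of $\inte K$. Let $\Pi_n$ be the space of polynomials of degree at most $n$, and put $M_n=\dim\Pi_n\sim n^d/d!$. A \emph{cubature formula of degree $m$} for $w$ is an identity
$$
\int_K p\,w\,dx=\sum_{i=1}^N a_i\,p(x_i)\qquad(p\in\Pi_m)
$$
with distinct nodes $x_i\in\RR^d$ and nonzero real coefficients $a_i$. The coefficients may have either sign, and the nodes may lie outside $K$. We write $N_m(w)$ for the least possible $N$.

A nonzero $p\in\Pi_n$ cannot vanish at all the nodes of a formula of degree $2n$. Hence
\begin{equation}\label{eq:dim}
N_{2n+1}(w)\geq N_{2n}(w)\geq M_n .
\end{equation}
A formula of degree $2n-1$ with $M_{n-1}$ nodes is called \emph{Gaussian}. When $d=1$ there is one for every $n$. The problem of how close (\ref{eq:dim}) is to the truth when $d\geq2$ goes back to Radon \cite{Ra}; see the accounts in \cite{CMS} and \cite{Xu25}.

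Gaussian formulas of all degrees do exist on certain regions with cusps (\cite{BSX}, \cite{LSX}), but these regions are not convex. M\"oller \cite{Mo} excluded Gaussian formulas for centrally symmetric weights. His bound adds $O(n^{d-1})$ to (\ref{eq:dim}), and it is attained in infinitely many degrees for the product Chebyshev weight on the square \cite{MP}. For formulas with positive coefficients, Yudin's method \cite{Yu} improves the leading term on the sphere, and Xu \cite{Xu03} carried it over to the ball. Antezana, Marzo and Ortega-Cerd\`a \cite{AMO} showed that for large $n$ the space $\Pi_n$ on the ball has no orthogonal basis of reproducing kernels, which means that $N_{2n}>M_n$ there.

Two questions have, as far as we know, remained open. On which convex bodies can (\ref{eq:dim}) be asymptotically sharp? Can a convex body carry Gaussian formulas of arbitrarily high degree? We answer both.

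Our tool comes from the work of Burns, Levenberg and Ma`u \cite{BLM15} on the Siciak-Zaharjuta extremal function. They describe this function and its Monge-Amp\`ere mass by means of extremal inscribed ellipses, which they sort according to their contact with $\partial K$. The ellipses through a point $x$ determine a symmetric convex body $\Omega_x$, whose definition we recall in Section 2. In Section 3 we use the contact conditions to decide when the bodies $\Omega_x$ tile space. In Section 4 we show that formulas with $(1+o(1))M_n$ nodes force them to do so. This gives our main result.

\vskip6pt
\noindent{\bf Theorem \ref{thm:main}.} {\it Let $K\subset\RR^d$, $d\geq2$, be a convex body that is neither a parallelogram nor a centrally symmetric hexagon. There is $c>0$ such that
$$
\liminf_{n\to\infty}\frac{N_{2n}(w)}{M_n}\geq1+c
$$
for every weight $w$ on $K$. If $d\geq3$, then $c$ depends only on $d$.}
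\vskip6pt

In particular, on a triangle, on a disk and on every convex body of dimension at least three, M\"oller's bound is attained in at most finitely many degrees. Section 5 treats the two excluded shapes. Both are true exceptions.

\vskip6pt
\noindent{\bf Theorem \ref{thm:hex}.} {\it Let $K\subset\RR^2$ be a parallelogram or a centrally symmetric hexagon. There is a positive weight $w\in C^\infty(K)$ with $\liminf N_{2n}(w)/M_n=1$. The formulas realizing this have positive coefficients and nodes in $K$.}
\vskip6pt

For Gaussian formulas there is no exception.

\vskip6pt
\noindent{\bf Theorem \ref{thm:gauss}.} {\it Let $w$ be a weight on a convex body in $\RR^d$, $d\geq2$. There is $c>0$ such that $N_{2n-1}(w)\geq M_{n-1}+cn$ for all large $n$. In particular, $w$ has Gaussian formulas in at most finitely many degrees.}
\vskip6pt

The idea of rescaling by $1/n$ to reach Fuglede's problem on exponential bases is taken from \cite{AMO}, where it is used for the ball. Scaling limits of the kind we need were obtained for the ball and the simplex by Kro\'o and Lubinsky \cite{KL}. Such limits and their bearing on redundancy in sampling are also the subject of a recent preprint of Huang \cite{Hu}. We have seen only part of that preprint, and it may overlap with Section 4. We claim no novelty for the scaling limit itself (Proposition \ref{prop:local}), but we prove the version that we use.

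\section{Background}

Here we collect the facts about inscribed ellipses, reproducing kernels and tilings that are needed later. Volume is denoted by $|\cdot|$, and the supremum norm on $L$ by $\|\cdot\|_L$.

For $x\in\inte K$ and $y\in\RR^d$, let $\delta(x,y)=\delta_K(x,y)$ be the infimum of those $s>0$ for which some ellipse
$$
\theta\mapsto x+a(1-\cos\theta)+s^{-1}y\sin\theta\qquad(a\in\RR^d)
$$
lies in $K$. Segments count as degenerate ellipses. Put
$$
\Omega_x=\Omega_x(K)=\{\xi\in\RR^d:\ \xi\cdot y\leq\delta(x,y)\hbox{ for all }y\},\qquad \lambda(x)=(2\pi)^{-d}|\Omega_x|.
$$
Let $V_K$ be the Siciak-Zaharjuta extremal function of $K$. It is continuous, and $(dd^cV_K)^d$ has total mass $(2\pi)^d$.

\begin{theorem}\label{thm:blmr}
The function $\delta$ is continuous on $\inte K\times\RR^d$ and is a norm in $y$. The measure $(dd^cV_K)^d$ is carried by $\inte K$, where it equals $d!\,|\Omega_x|\,dx$. In particular $\int_K\lambda\,dx=1/d!$.
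\end{theorem}

\begin{proof}
See Theorem 1.1 and Sections 3 and 4 of \cite{BLMR}.
\end{proof}

Thus $\delta(x,\cdot)$ is the support function of $\Omega_x$. Enlarging $K$ decreases $\delta$, and dilating $K$ about $x$ by a factor $t$ divides $\delta(x,\cdot)$ by $t$. It follows that $\Omega_x(K_j)\to\Omega_x(K)$ whenever $K_j\to K$ in the Hausdorff metric and $x\in\inte K$.

Let $\cA$ be the cone of affine functions that are nonnegative on $K$, and write $\phi'$ for the linear part of $\phi$. The minimum of $\phi$ on the ellipse
\begin{equation}\label{eq:ell}
r(\theta)=\tfrac12(P+Q)+\tfrac12(P-Q)\cos\theta+y\sin\theta
\end{equation}
is $\frac12(\phi(P)+\phi(Q))-\bigl(\frac14(\phi(P)-\phi(Q))^2+\phi'(y)^2\bigr)^{1/2}$. So for $P,Q\in K$ this ellipse lies in $K$ if and only if
\begin{equation}\label{eq:crit}
\phi(P)\phi(Q)\geq\phi'(y)^2\qquad\hbox{for all }\phi\in\cA.
\end{equation}
In that case, equality holds for $\phi$ exactly when $\phi$ has a zero on the ellipse. Also, $\delta(x,y)\leq1$ if and only if (\ref{eq:crit}) holds with $P=x$ and some $Q\in K$.

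\begin{lemma}\label{lem:growth}
If $p\in\Pi_n$, $x\in\inte K$ and $y\in\RR^d$, then $|p(x+iy)|\leq e^{n\delta(x,y)}\|p\|_K$.
\end{lemma}

\begin{proof}
Let $\tau=\delta(x,y)>0$, and choose $Q\in K$ with $\phi(x)\phi(Q)\geq\phi'(y)^2/\tau^2$ on $\cA$. The point $P=Q+2(x-Q)/(1+\cosh\tau)$ lies in $K$. Since $2(\cosh\tau-1)\geq\tau^2$,
$$
\phi(P)\phi(Q)\geq\frac{2\phi'(y)^2}{\tau^2(1+\cosh\tau)}\geq\frac{\phi'(y)^2}{\sinh^2\tau}.
$$
Hence the ellipse (\ref{eq:ell}), with $y/\sinh\tau$ in place of $y$, lies in $K$. It satisfies $r(i\tau)=x+iy$. As $p\circ r$ is a trigonometric polynomial of degree at most $n$, we get $|p(r(i\tau))|\leq e^{n\tau}\|p\|_K$.
\end{proof}

Let $w$ be a weight, extended by zero outside $K$. For compact $L\subset\inte K$,
\begin{equation}\label{eq:nik}
\|p\|_L\leq C_L\,n^{d/2}\|p\|_{L^2(w)}\qquad(p\in\Pi_n,\ n\geq1).
\end{equation}
To see this, expand $p$ in products of Legendre polynomials on a small cube centered at a point of $L$. Now let $L$ run through homothetic copies of $K$ increasing to $\inte K$. Then $\max_KV_L\to0$, so the Bernstein-Walsh inequality and (\ref{eq:nik}) give $\|p\|_K\leq C_\epsilon e^{\epsilon n}\|p\|_{L^2(w)}$ for each $\epsilon>0$. This is the Bernstein-Markov property.

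For a space $W$ of real polynomials, let $B_W(x,y)$ be its reproducing kernel in $L^2(w)$.

\begin{theorem}\label{thm:bbw}
The measures $n^{-d}B_{\Pi_n}(x,x)w(x)\,dx$ converge weakly to $\lambda(x)\,dx$.
\end{theorem}

\begin{proof}
By \cite{BBW}, the Bernstein-Markov property implies that $M_n^{-1}B_{\Pi_n}(x,x)w(x)\,dx$ converges weakly to $(2\pi)^{-d}(dd^cV_K)^d$. Apply Theorem \ref{thm:blmr}.
\end{proof}

For a convex body $\Omega=-\Omega$, let $PW(\Omega)$ be the space of functions in $L^2(\RR^d)$ whose Fourier transform is supported in $\Omega$. Its reproducing kernel is $k_\Omega(u-v)$, where $k_\Omega(u)=(2\pi)^{-d}\int_\Omega e^{iu\cdot\xi}\,d\xi$. The body $\Omega$ is \emph{spectral} if $L^2(\Omega)$ has an orthogonal basis of exponentials, or equivalently if $PW(\Omega)$ has an orthogonal basis of translates of $k_\Omega$. We say that $\Omega$ \emph{tiles} if it tiles $\RR^d$ by translations.

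\begin{theorem}\label{thm:fuglede}
\begin{enumerate}
\item Every spectral convex body tiles.
\item A convex body that tiles is a centrally symmetric polytope with centrally symmetric facets.
\item The planar convex bodies that tile are the parallelograms and the centrally symmetric hexagons, and each of them tiles by a lattice.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (1) is the theorem of Lev and Matolcsi \cite{LM}. For the classical parts (2) and (3), see \cite{Mc}.
\end{proof}

\section{The shape of $\Omega_x$}

\subsection{Ellipses that touch both sides of a strip}

In the plane, an extremal ellipse is held in place by a circumscribed strip or triangle (\cite{BLMR}, \cite{BLM15}). We begin with a dual form of this fact that holds in every dimension.

\begin{proposition}\label{prop:dual}
For $x\in\inte K$ and $y\in\RR^d$,
$$
\delta(x,y)^2=\max\sum_i\frac{\phi_i'(y)^2}{\phi_i(x)},
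$$
the maximum being over finite families $\phi_i\in\cA\setminus\{0\}$ with $\sum\phi_i\equiv1$.
\end{proposition}

\begin{proof}
We may assume $\delta(x,y)=1$. Put $I(\phi)=\phi'(y)^2/\phi(x)$. By (\ref{eq:crit}) there is $Q$ with $I(\phi)\leq\phi(Q)$ on $\cA\setminus\{0\}$, so each sum is at most $1$.

The set $\cA_x=\{\phi\in\cA:\phi(x)=1\}$ is compact and convex, and the constant $1$ lies in its relative interior. Let $s^2$ be the value at $1$ of the least concave majorant of $I$ on $\cA_x$. By compactness and the homogeneity of $I$, the number $s^2$ is the largest of the sums in the statement. It is positive because $y\neq0$. A supergradient of the majorant at $1$ is a vector $z$ with $I(\phi)\leq s^2+\phi'(z)$ on $\cA_x$. So $I(\phi)\leq s^2\phi(Q')$ on $\cA\setminus\{0\}$, where $Q'=x+z/s^2$. This implies $Q'\in K$ and $\delta(x,y)\leq s$.
\end{proof}

Let $\cS$ be the compact set of affine functions $\ell$ with $\ell(K)=[-1,1]$. These correspond to the strips circumscribed about $K$. Put
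$$
v_\ell(x)=\frac{\ell'}{\sqrt{1-\ell(x)^2}} .
$$
For the family $\frac12(1\pm\ell)$ the sum in Proposition \ref{prop:dual} is $(v_\ell(x)\cdot y)^2$. Hence $v_\ell(x)\in\Omega_x$.

Let $\cS_0$ consist of those $\ell\in\cS$ for which $\ell'$ is normal to a facet, that is, a $(d-1)$-dimensional face, of $K-K$. A convex body has at most countably many facets, so $\cS_0$ is countable.

\begin{lemma}\label{lem:vertex}
If $\Omega_x$ is a polytope, each of its vertices equals $v_\ell(x)$ for some $\ell\in\cS_0$.
\end{lemma}

\begin{proof}
Let $v$ be a vertex. Let $Y$ be the set of $y$ in the interior of the normal cone at $v$ with $v\cdot y=1$. It is a nonempty relatively open subset of a hyperplane, and $\delta(x,\cdot)=1$ on $Y$.

Fix $y\in Y$, take a maximizing family $\phi_i$, and put $q(z)=\sum\phi_i'(z)^2/\phi_i(x)$. If $z\perp v$ and $|t|$ is small, then $q(y+tz)\leq1=q(y)$. This forces $q(z)=0$, so every $\phi_i'$ is a multiple of $v$. Choose $\ell\in\cS$ with $\ell'$ a positive multiple of $v$. Then
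$$
\phi_i=\alpha_i\frac{1+\ell}2+\beta_i\frac{1-\ell}2,\qquad \alpha_i,\beta_i\geq0,\quad\sum\alpha_i=\sum\beta_i=1.
$$
By the Cauchy-Schwarz inequality, $\phi\mapsto\phi'(y)^2/\phi(x)$ is subadditive. Hence $1=q(y)\leq(v_\ell(x)\cdot y)^2$. Since $v_\ell(x)\in\Omega_x$ is a positive multiple of $v$, it equals $v$.

It remains to show that $\ell\in\cS_0$. Write $\ell(x)=\cos\theta_0$ with $0<\theta_0<\pi$. For each $y\in Y$ we have $\ell'(y)=\sin\theta_0$, and there is an ellipse (\ref{eq:ell}) in $K$ with $P=x$. Applying (\ref{eq:crit}) to $1+\ell$ and to $1-\ell$ gives $\ell(Q)=-\ell(x)$, so $\ell(r(\theta))=\cos(\theta-\theta_0)$. Thus the ellipse touches the faces $F_\pm=K\cap\{\ell=\pm1\}$ at $P_+=r(\theta_0)$ and $P_-=r(\theta_0+\pi)$. By (\ref{eq:ell}),
$$
y\sin\theta_0=\frac{1+\cos\theta_0}2P_+-\frac{1-\cos\theta_0}2P_--x\cos\theta_0 .
$$
As $y$ ranges over the $(d-1)$-dimensional set $Y$, the directions parallel to $F_+$ and $F_-$ must together span a hyperplane. So the face $F_+-F_-$ of $K-K$ is a facet.
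\end{proof}

\subsection{Dimension three and higher}

\begin{proposition}\label{prop:d3}
If $d\geq3$, the set of $x\in\inte K$ for which $\Omega_x$ tiles has measure zero.
\end{proposition}

\begin{proof}
Suppose $\Omega_x$ tiles. One of its facets is a centrally symmetric polytope of dimension at least $2$, so it has distinct vertices with $v_1+v_3=v_2+v_4$. The points $v_1,v_2,v_3$ are not collinear and lie in a hyperplane that misses the origin. Hence they are linearly independent.

By Lemma \ref{lem:vertex}, $v_k=v_{\ell_k}(x)$ with $\ell_k\in\cS_0$. We have $\ell_4'=c_1\ell_1'+c_2\ell_2'+c_3\ell_3'$, with coefficients determined by the quadruple $(\ell_k)$. Comparing this with $v_4=v_1-v_2+v_3$ gives
$$
c_1^2\bigl(1-\ell_1(x)^2\bigr)=1-\ell_4(x)^2=c_2^2\bigl(1-\ell_2(x)^2\bigr).
$$
Here $c_1\neq0$, and $\ell_1',\ell_2'$ are independent. So $x$ lies in the zero set of a nonzero polynomial that depends only on the quadruple. There are only countably many quadruples.
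\end{proof}

\subsection{The plane}

The next proposition says that strips account for all extremal ellipses only when $K$ is symmetric. The corresponding question for $V_K$ is studied in \cite{BCL} and \cite{BLM05}. We give a direct proof of what we need.

\begin{proposition}\label{prop:sym}
Let $d=2$, and suppose that $\delta(x,y)=\max_{\ell\in\cS}v_\ell(x)\cdot y$ for all $x\in\inte K$ and $y\in\RR^2$. Then $K$ is centrally symmetric.
\end{proposition}

\begin{proof}
Put $S=\frac12(K-K)$. We first show that every solid ellipse $E\subset S$ centered at $0$ has a translate in $K$. By approximation we may assume that $E$ is nondegenerate. Let $sE+t$ be a largest homothetic copy of $E$ in $K$, and suppose $s<1$. Then $K\neq sE+t$, since otherwise $S=sE$. So the boundary of $sE+t$ can be written as in (\ref{eq:ell}) with $P=x\in\inte K$.

For $\ell\in\cS$, the range of $\ell\circ r$ is an interval $[\alpha,\beta]\subset[-1,1]$ of length at most $2s<2$. Therefore
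$$
\ell'(y)^2=(\beta-\ell(x))(\ell(x)-\alpha)<1-\ell(x)^2 .
$$
By hypothesis, $\sigma:=\delta(x,y)<1$. Choose $Q_0\in K$ with $\phi(x)\phi(Q_0)\geq\phi'(y)^2/\sigma^2$ on $\cA$, and put $\tilde Q=\sigma^2Q_0+(1-\sigma^2)x$. Then $\phi(x)\phi(\tilde Q)>\phi'(y)^2$ for all $\phi\in\cA_x$. If $\phi\in\cA_x$ has a zero on our ellipse, then $\phi(x)\phi(Q)=\phi'(y)^2$, and so $\phi'(\tilde Q-Q)>0$. Since $\cA_x$ is compact, a small translation in the direction $\tilde Q-Q$ moves the ellipse into $\inte K$. This contradicts the maximality of $s$.

Next we show that the translations can be taken equal. Let $h$ be the support function of $S$, and choose $\kappa>0$ with $h(\xi)\geq\kappa|\xi|$. Let $\cE$ be the compact convex set of positive semidefinite matrices $A$ with $h_A(\xi):=(A\xi\cdot\xi)^{1/2}\leq h(\xi)$ for all $\xi$. For $A\in\cE$ choose $t_A$ such that the ellipse with support function $h_A(\xi)+t_A\cdot\xi$ lies in $K$.

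Let $A,B\in\cE$ and suppose $\tau=t_A-t_B\neq0$. The width of $K$ in the direction $\xi$ is $2h(\xi)$, so $2h\geq h_A+h_B+|\tau\cdot\xi|$. Since $h^2-h_A^2\geq h(h-h_A)$, and likewise for $B$,
$$
2h^2-h_A^2-h_B^2\geq h\,|\tau\cdot\xi|\geq\kappa\,(\tau\cdot\xi)^2/|\tau| .
$$
Hence $\frac12(A+B)+\frac{\kappa}{2|\tau|}\tau\tau^T\in\cE$.

For each positive definite $G$, choose $A(G)\in\cE$ maximizing $\tr(GA)$. Put $t(G)=t_{A(G)}$, and let $\mu(G)$ be the least eigenvalue of $G$. Taking $A=A(G)$ and $B=A(G')$ above, maximality gives
$$
\kappa\,\mu(G)\,|t(G)-t(G')|\leq\tr\bigl(G(A-B)\bigr)\leq\tr\bigl((G-G')(A(G)-A(G'))\bigr).
$$
Divide the segment from $G$ to $G'$ into $k$ equal parts and add the corresponding inequalities. The right-hand sides telescope to $O(1/k)$. Thus $t(G)=t$ is independent of $G$.

Finally, take $G=\xi\xi^T+\epsilon\,\mathrm{Id}$. Since $\cE$ contains the matrices of all centered segments in $S$, we have $h_{A(G)}(\xi)\to h(\xi)$ as $\epsilon\to0$. So $S+t\subset K$. These two bodies have the same widths, hence they coincide.
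\end{proof}

We now put the two cases together.

\begin{theorem}\label{thm:tile}
Let $K\subset\RR^d$, $d\geq2$, be a convex body. Then $\Omega_x$ tiles for almost every $x\in\inte K$ if and only if $K$ is a parallelogram or a centrally symmetric hexagon. In that case $\Omega_x$ tiles for every $x\in\inte K$.
\end{theorem}

\begin{proof}
Suppose $\Omega_x$ tiles for almost every $x$. By Proposition \ref{prop:d3}, $d=2$. By Lemma \ref{lem:vertex} and continuity in $x$, the hypothesis of Proposition \ref{prop:sym} holds, and every $\Omega_x$ is a polygon with at most six vertices. So $K$ is symmetric, say about $0$. Then $\Omega_0$ is the polar of $K$, and $K$ has at most six sides.

Conversely, let $K=\{|\ell_k|\leq1,\ k=1,2,3\}$ with linear $\ell_k\in\cS$, not necessarily distinct. If $|v_{\ell_k}(x)\cdot y|\leq1$ for all $k$, then the ellipse $x\cos\theta+y\sin\theta$ lies in $K$. So $\Omega_x$ is the convex hull of the points $\pm v_{\ell_k}(x)$, and it tiles.
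\end{proof}

\begin{example}\rm
Let $K$ be a simplex with barycentric coordinates $\phi_0,\dots,\phi_d$. Proposition \ref{prop:dual} and subadditivity give $\delta(x,y)^2=\sum\phi_k'(y)^2/\phi_k(x)$, so every $\Omega_x$ is an ellipsoid. If $K$ is the regular octahedron centered at $0$, then $\Omega_0$ is a cube and tiles, although almost no other $\Omega_x$ does.
\end{example}

\section{Lower bounds for the number of nodes}

\subsection{Reproducing kernels at the scale $1/n$}

Given $n$, a point $x$ and a space $W\subset\Pi_n$, put
$$
k^x_W(u,v)=n^{-d}w(x)\,B_W\Bigl(x+\frac un,\,x+\frac vn\Bigr),\qquad d\omega^x(u)=\frac{w(x+u/n)}{w(x)}\,du .
$$
At almost every $x\in K$, the measures $\omega^x$ tend to Lebesgue measure in total variation on bounded sets as $n\to\infty$. The following proof combines the entire function method of Lubinsky \cite{Lu} with the comparison of a pointwise upper bound and the total mass, as in \cite{Be}.

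\begin{proposition}\label{prop:local}
Let $0<s\leq1$ and $R>0$. As $n\to\infty$,
$$
\sup_{|u|,|v|\leq R}\bigl|k^x_{\Pi_{\lfloor sn\rfloor}}(u,v)-k_{s\Omega_x}(u-v)\bigr|\longrightarrow0
$$
in measure, as a function of $x\in K$.
\end{proposition}

\begin{proof}
By rescaling it is enough to treat $s=1$. Write $k_n=k^x_{\Pi_n}$.

Let $x\in\inte K$ be a Lebesgue point of $w$. Consider the functions
$$
f(u)=n^{-d/2}w(x)^{1/2}p(x+u/n),\qquad p\in\Pi_n,\quad\|p\|_{L^2(w)}\leq1.
$$
Apply (\ref{eq:nik}) and Lemma \ref{lem:growth} to $L=x+t(K-x)$, where $t<1$. For $u$ bounded and $n$ large we obtain $|f(u+iv)|\leq C_t\exp\delta_L(x+u/n,v)$. So these functions form a normal family on $\CC^d$. Any limit $f$ as $n\to\infty$ satisfies $\|f\|_{L^2(\RR^d)}\leq1$ and $|f(u+iv)|\leq C_t\exp(\delta(x,v)/t)$ for every $t<1$. By the Paley-Wiener theorem, $f\in PW(\Omega_x)$.

Since $k_n(v,v)^{1/2}$ is the supremum of $|f(v)|$ over the functions of index $n$, the functions $k_n(v,v)$ are locally equicontinuous. For the same reason, $g_n(x):=k_n(0,0)$ satisfies $\limsup g_n(x)\leq k_{\Omega_x}(0)=\lambda(x)$.

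By (\ref{eq:nik}), $g_n\leq C_L^2w$ on each compact $L\subset\inte K$. Dominated convergence gives $(g_n-\lambda)_+\to0$ in $L^1_{\rm loc}(\inte K)$. Together with Theorem \ref{thm:bbw}, this shows that $g_n\to\lambda$ in $L^1_{\rm loc}(\inte K)$. So every subsequence has a further subsequence along which, for almost every $x$ and all $R$,
$$
\int_{|v|\leq R}|g_n(x+v/n)-\lambda(x)|\,dv\to0 .
$$
Fix such a Lebesgue point $x$. Then $k_n(v,v)\to\lambda(x)$ locally in measure, and hence locally uniformly.

Let $v_n\to v$. The functions $k_n(\cdot,v_n)/k_n(v_n,v_n)^{1/2}$ belong to the normal family above. Each limit $f$ lies in the unit ball of $PW(\Omega_x)$ and has $f(v)=\lambda(x)^{1/2}$. By the equality case of the Cauchy-Schwarz inequality, $f=\lambda(x)^{-1/2}k_{\Omega_x}(\cdot-v)$. Thus $k_n(u,v)\to k_{\Omega_x}(u-v)$ locally uniformly along the subsequence, which proves the proposition.
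\end{proof}

\subsection{Formulas with few nodes}

We allow the body and the weight to vary, so that the final constant is uniform.

\begin{proposition}\label{prop:spec}
Let $K_j\to K$ be convex bodies, and let $w_j$ be a weight on $K_j$. Suppose $\liminf_nN_{2n}(w_j)/M_n\to1$ as $j\to\infty$. Then $\Omega_x(K)$ is spectral for almost every $x\in\inte K$.
\end{proposition}

\begin{proof}
\emph{Choice of the degrees.} Fix a sequence of values of $s\in(0,1]$ that contains $1$ and accumulates at $1$. After passing to a subsequence in $j$, there are arbitrarily large $n=n_j$ for which $w_j$ has a formula of degree $2n$ with at most $(1+2^{-j})M_n$ nodes.

Take $n_j\geq j$ so large that the following holds outside a subset of $K_j$ of measure $2^{-j}$. The supremum in Proposition \ref{prop:local}, with $R=j$, is at most $1/j$ for the first $j$ values of $s$; and $\omega^x-du$ has total variation at most $1/j$ on $\{|u|\leq j\}$. From now on, kernels and measures refer to $w_j$ and $n=n_j$, and limits are taken as $j\to\infty$. Write $\Omega=\Omega_x(K)$. By the Borel-Cantelli lemma, for almost every $x\in\inte K$ and each $s$,
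\begin{equation}\label{eq:conv}
k^x_{\Pi_{\lfloor sn\rfloor}}(u,v)\to k_{s\Omega}(u-v)\ \hbox{ locally uniformly},
\end{equation}
and $\omega^x\to du$ in total variation on bounded sets.

\smallskip
\emph{Removing the negative nodes.} Let $X^+$ and $X^-$ be the sets of nodes with positive and with negative coefficient. No nonzero $p\in\Pi_n$ vanishes on $X^+$, since this would give $\int p^2w_j\leq0$. So $\#X^+\geq M_n$ and $\#X^-\leq2^{-j}M_n$. Let
$$
W_s=\{p\in\Pi_{\lfloor sn\rfloor}:\ p=0\hbox{ on }X^-\}.
$$
The map $p\mapsto(\sqrt{a_i}\,p(x_i))_{x_i\in X^+}$ is an isometry on $W_1$. Therefore the matrix $P_{il}=\sqrt{a_ia_l}\,B_{W_1}(x_i,x_l)$, indexed by $X^+$, is an orthogonal projection of rank $\dim W_1$. In particular,
\begin{equation}\label{eq:proj}
\sum_{l\neq i}P_{il}^2=P_{ii}-P_{ii}^2\leq1-P_{ii}.
\end{equation}
Each of the positive measures
$$
\nu=\sum_{x_i\in X^+}(1-P_{ii})\,\delta_{x_i},\qquad d\nu_s=\bigl(B_{\Pi_{\lfloor sn\rfloor}}-B_{W_s}\bigr)(y,y)\,w_j(y)\,dy
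$$
has mass at most $2^{-j}M_n$. By Fubini's theorem, the mass that it gives to the ball of radius $R/n$ about $x$ has integral $O(R^d2^{-j})$ with respect to $x$. This is summable in $j$. So for almost every $x$ these masses tend to zero, for all $R$ and $s$. Fix an $x$ with all the properties obtained so far, and drop it from the notation.

The kernel $\Delta=k_{\Pi_{\lfloor sn\rfloor}}-k_{W_s}$ is positive semidefinite, and the statement about $\nu_s$ says that $\int_{|u|\leq R}\Delta(u,u)\,d\omega\to0$. Writing $k=k_{\Pi_{\lfloor sn\rfloor}}$, we also have
$$
\bigl|\Delta(u,u)^{1/2}-\Delta(v,v)^{1/2}\bigr|^2\leq k(u,u)+k(v,v)-2k(u,v),
$$
because orthogonal projections do not increase distances. By (\ref{eq:conv}), it follows that $\Delta\to0$ locally uniformly. Hence
\begin{equation}\label{eq:convW}
k_{W_s}(u,v)\to k_{s\Omega}(u-v)\ \hbox{ locally uniformly}.
\end{equation}

\smallskip
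\emph{Orthogonality.} For $x_i\in X^+$ put $t_i=n(x_i-x)$ and $m_i=n^da_i/w_j(x)$, and let $\sigma_j=\sum m_i\delta_{t_i}$. Then $P_{il}=\sqrt{m_im_l}\,k_{W_1}(t_i,t_l)$. The statement about $\nu$ shows that $P_{ii}\to1$ uniformly over the nodes with $|t_i|\leq R$. By (\ref{eq:proj}) and (\ref{eq:convW}), uniformly over such nodes,
$$
m_i\to1/k_\Omega(0),\qquad k_\Omega(t_i-t_l)\to0\quad(i\neq l).
$$
Since $k_\Omega$ is continuous and $k_\Omega(0)>0$, these nodes stay uniformly separated. Along a subsequence, $\sigma_j$ therefore converges vaguely to $\sigma=k_\Omega(0)^{-1}\sum_{t\in\Lambda}\delta_t$, where $\Lambda$ is discrete and $k_\Omega(t-t')=0$ for distinct $t,t'\in\Lambda$. Thus the functions $e_t=k_\Omega(0)^{-1/2}k_\Omega(\cdot-t)$, $t\in\Lambda$, are orthonormal in $PW(\Omega)$.

\smallskip
\emph{Completeness.} Fix $s<1$ in our sequence and $v\in\RR^d$. Put $f_j=k_{W_s}(\cdot,v)$ and $f=k_{s\Omega}(\cdot-v)$. By the reproducing property, $\int f_j^2\,d\omega=f_j(v)\to f(v)=\int f^2\,du$. With (\ref{eq:convW}), this shows that $f_j^2\omega\to f^2du$ in total variation on all of $\RR^d$. The elements of $W_s$ vanish on $X^-$, so the cubature formula gives
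\begin{equation}\label{eq:exact}
\int\psi f_j^2\,d\sigma_j=\int\psi f_j^2\,d\omega\qquad\hbox{whenever }\deg\psi\leq2(1-s)n.
\end{equation}

We use this to show that no mass escapes to infinity. Let $D$ exceed the diameters of all the $K_j$, and let $0<\epsilon<1-s$. Choose $m\equiv3\pmod4$ with $m/n\to\epsilon$. With $T_m$ the Chebyshev polynomial, put
$$
\psi(u)=1+\frac{T_m(\rho)}{m\rho},\qquad\rho=\frac{|u|}{nD}.
$$
This is a polynomial in $u$ of degree $m-1$. For $\rho=\sin\theta\leq1$ it equals $1-\sin(m\theta)/(m\sin\theta)$, and for $\rho>1$ it exceeds $1$. So $\psi\geq0$ everywhere, $\psi\leq2$ on the support of $\omega$, and $\psi\geq\frac12$ where $\rho\geq2/m$. By (\ref{eq:exact}),
$$
\limsup_j\int_{|u|\geq3D/\epsilon}f_j^2\,d\sigma_j\leq2\int\Bigl(1-\frac{\sin(\epsilon|u|/D)}{\epsilon|u|/D}\Bigr)f^2\,du ,
$$
and the right-hand side tends to $0$ with $\epsilon$.

We may therefore pass to the limit in (\ref{eq:exact}) with $\psi=1$. This gives
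$$
\sum_{t\in\Lambda}\langle f,e_t\rangle^2=\int f^2\,d\sigma=\|f\|^2 .
$$
So $f$ lies in the closed span of the $e_t$. Letting $s\to1$, the same is true of $k_\Omega(\cdot-v)$ for every $v$. Hence the $e_t$ form an orthonormal basis of $PW(\Omega)$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K\subset\RR^d$, $d\geq2$, be a convex body that is neither a parallelogram nor a centrally symmetric hexagon. There is $c>0$ such that
$$
\liminf_{n\to\infty}\frac{N_{2n}(w)}{M_n}\geq1+c
$$
for every weight $w$ on $K$. If $d\geq3$, then $c$ depends only on $d$.
\end{theorem}

\begin{proof}
If there is no such $c$, apply Proposition \ref{prop:spec} with $K_j=K$. By Theorem \ref{thm:fuglede}, almost every $\Omega_x$ tiles, contrary to Theorem \ref{thm:tile}.

Now let $d\geq3$, and suppose that no $c$ works for all bodies. The numbers $N_m(w)$ are affine invariants. By John's theorem and Blaschke's selection theorem, we may assume that the offending bodies $K_j$ converge to a convex body. The same contradiction follows.
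\end{proof}

\section{Parallelograms and hexagons}

\subsection{Formulas with asymptotically few nodes}

In this subsection $K$ is a parallelogram or a centrally symmetric hexagon. We first build approximate formulas out of lattice tilings by the bodies $\Omega_x$. The link between lattice packings and cubature is familiar in the periodic case; see \cite{CL}. We write $O(n^{-\infty})$ for a quantity that is $O(n^{-A})$ for every $A$.

\begin{lemma}\label{lem:approx}
Let $w\in C^\infty(K)$ be positive and let $\epsilon>0$. For all large $n$ there is a sum $J_n(p)=\sum a_ip(x_i)$ with $a_i>0$, $x_i\in K$ and at most $(1+\epsilon)M_n$ terms, such that
$$
\Bigl|J_n(p)-\int_Kpw\,dx\Bigr|\leq O(n^{-\infty})\,\|p\|_K\qquad\hbox{uniformly for }p\in\Pi_{2n}.
$$
\end{lemma}

\begin{proof}
Each point of $K$ has a neighborhood in $K$ that is a parallelogram. So we can fix parallelograms $P_1,\dots,P_b\subset K$ and smooth functions $\rho_k\geq0$ with $\sum\rho_k=1$ on $K$ and $\rho_k=0$ on $K\setminus P_k$.

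Let $\eta>0$. Choose finitely many disjoint closed squares $S_j\subset\inte K$ with centers $z_j$, and functions $\chi_j\in C_c^\infty(\inte S_j)$ with $0\leq\chi_j\leq1$, so that
\begin{itemize}
\item $(1+\eta)^{-1}\Omega_{z_j}\subset\Omega_x\subset(1+\eta)\Omega_{z_j}$ for $x\in S_j$;
\item $\chi_0=1-\sum\chi_j$ vanishes on $K\setminus F$, where $F$ is compact and $|F|<\eta$.
\end{itemize}

\emph{The remainder.} On $P_k$, apply the product Gauss-Legendre formula with $2n\times2n$ nodes to $\rho_k\chi_0w\,p$. The smooth function $\rho_k\chi_0w$ is within $O(n^{-\infty})$ of $\Pi_n$ on $P_k$, so the error is $O(n^{-\infty})\|p\|_K$. Only nodes in $F$ contribute. The Gauss-Legendre nodes are asymptotically distributed according to a product arcsine measure, which is absolutely continuous. Hence for large $n$ these formulas use at most $\gamma(\eta)n^2$ nodes in all, where $\gamma(\eta)\to0$ as $\eta\to0$.

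\emph{The squares.} Fix $j$ and put $g=\chi_jw$. By Theorems \ref{thm:tile} and \ref{thm:fuglede}, the body $(1+\eta)^2\Omega_{z_j}$ tiles by a lattice $\Gamma$. Let $\Lambda=(2\pi/n)\Gamma^*$, where $\Gamma^*$ is the dual lattice. The Poisson summation formula gives
\begin{equation}\label{eq:poisson}
\det\Lambda\sum_{t\in\Lambda}g(t)p(t)-\int gp\,dx=\sum_{\xi\in\Gamma\setminus\{0\}}\int g(x)p(x)e^{-in\xi\cdot x}\,dx .
\end{equation}
A point $\xi\in\Gamma\setminus\{0\}$ is not interior to $2(1+\eta)^2\Omega_{z_j}$. Let $y$ be a unit vector maximizing $\xi\cdot y/\delta(z_j,y)$. Then $\xi\cdot y\geq2(1+\eta)\delta(x,y)$ on $S_j$, and $\xi\cdot y$ is at least a constant times $|\xi|$. By Lemma \ref{lem:growth}, the function $\Phi(z)=p(z)e^{-in\xi\cdot z}$ satisfies
$$
|\Phi(x-ity)|\leq e^{-c\,n|\xi|t}\|p\|_K\qquad(x\in S_j,\ t\geq0),
$$
with $c>0$ independent of $n$ and $\xi$. Let $\partial_y$ be the derivative in the direction $y$, and put
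$$
I(t)=\int\sum_{k=0}^A\frac{(-it)^k}{k!}\,\partial_y^kg(x)\,\Phi(x-ity)\,dx .
$$
Then $I(\infty)=0$, and integration by parts gives
$$
I'(t)=i\,\frac{(-it)^A}{A!}\int\partial_y^{A+1}g(x)\,\Phi(x-ity)\,dx .
$$
So $|I(0)|\leq C_A(n|\xi|)^{-A-1}\|p\|_K$, and (\ref{eq:poisson}) is $O(n^{-\infty})\|p\|_K$.

The number of points of $\Lambda$ in $S_j$ is asymptotic to
$$
n^2(1+\eta)^4\lambda(z_j)|S_j|\leq n^2(1+\eta)^6\int_{S_j}\lambda\,dx .
$$
By Theorem \ref{thm:blmr}, all the formulas together use at most $\bigl(\frac12(1+\eta)^6+\gamma(\eta)+o(1)\bigr)n^2$ nodes. Since $M_n\sim n^2/2$, it suffices to take $\eta$ small.
\end{proof}

We make these formulas exact by changing the weight.

\begin{theorem}\label{thm:hex}
Let $K\subset\RR^2$ be a parallelogram or a centrally symmetric hexagon. There is a positive weight $w\in C^\infty(K)$ with $\liminf N_{2n}(w)/M_n=1$. The formulas realizing this have positive coefficients and nodes in $K$.
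\end{theorem}

\begin{proof}
Start with $w_0=1$ and $n_0=0$. Suppose $n_j$ and a smooth positive $w_j$ have been chosen. Let $J_n$ be given by Lemma \ref{lem:approx} for $w_j$ and $\epsilon=1/(j+1)$.

On the fixed space $\Pi_{2n_j}$, the bilinear form $J_n(qp)$ tends to the positive definite form $\int qpw_j$. So for large $n$ there is $q\in\Pi_{2n_j}$ with $\|q\|_K=O(n^{-\infty})$ and
$$
\tilde J_n(p):=J_n\bigl((1+q)p\bigr)=\int pw_j\,dx\qquad(p\in\Pi_{2n_j}).
$$
The sum $\tilde J_n$ has the same nodes as $J_n$, has positive coefficients, and satisfies the same error estimate on $\Pi_{2n}$. Define $g\in\Pi_{2n}$ by
$$
\int_Kgp\,dx=\tilde J_n(p)-\int_Kpw_j\,dx\qquad(p\in\Pi_{2n}).
$$
Then $g$ is orthogonal to $\Pi_{2n_j}$, and $\|g\|_{L^2(K)}^2\leq O(n^{-\infty})\|g\|_K$. The inequalities of Nikolskii and Markov on $K$ lose only powers of $n$, so $\|g\|_{C^j(K)}=O(n^{-\infty})$. Choose $n=n_{j+1}>n_j$ with $\|g\|_{C^j(K)}\leq2^{-j-2}$, and put $w_{j+1}=w_j+g$.

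The $w_j$ converge in $C^\infty(K)$ to a weight $w\geq\frac12$. This weight has the same moments as $w_j$ up to degree $2n_j$. For $j\geq1$ it therefore has a positive formula of degree $2n_j$ with at most $(1+1/j)M_{n_j}$ nodes, all in $K$.
\end{proof}

\subsection{Gaussian formulas}

To finish, we test the leading parts of orthogonal polynomials on inscribed ellipses. The first step below is the familiar link between nodes and common zeros of orthogonal polynomials (see \cite{CMS}).

\begin{theorem}\label{thm:gauss}
Let $w$ be a weight on a convex body in $\RR^d$, $d\geq2$. There is $c>0$ such that $N_{2n-1}(w)\geq M_{n-1}+cn$ for all large $n$. In particular, $w$ has Gaussian formulas in at most finitely many degrees.
\end{theorem}

\begin{proof}
Since $N_{2n-1}\geq N_{2n-2}$, Theorem \ref{thm:main} leaves only the case of a centrally symmetric $K\subset\RR^2$. By John's theorem we may assume $\{|x|\leq1\}\subset K\subset\{|x|\leq\sqrt2\}$. In this proof polynomials have complex coefficients, and $\|\cdot\|$ is the norm of $L^2(w)$.

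Take a formula of degree $2n-1$ with $M_{n-1}+r$ nodes. We may assume $2r+2\leq n$. For $H$ homogeneous of degree $n$, let $p_H\in H+\Pi_{n-1}$ be orthogonal to $\Pi_{n-1}$. It is the element of least norm in $H+\Pi_{n-1}$.

The vector $(a_ip_H(x_i))_i$ annihilates the restriction of $\Pi_{n-1}$ to the nodes, which has dimension $M_{n-1}$. Hence the space $Z$ of those $H$ for which $p_H$ vanishes at every node has codimension at most $r$. The error functional $\mathcal R(f)=\int fw-\sum a_if(x_i)$ vanishes on $\Pi_{2n-1}$, so
\begin{equation}\label{eq:hankel}
\|p_H\|^2=\mathcal R(|p_H|^2)=\mathcal R(|H|^2)\qquad(H\in Z).
\end{equation}

Choose $m\in\{2r,2r+1\}$ so that $k=n-m$ is even. The homogeneous polynomials of degree $m$ form a space of dimension $m+1>2r$. So one of them, $G\neq0$, has
$$
H_1=(x_1+ix_2)^kG\in Z\quad\hbox{and}\quad H_2=(x_1^2+x_2^2)^{k/2}G\in Z .
$$
Normalize $G$ to have maximum modulus $1$ on the unit ball of $\CC^2$. Since $|H_1|=|H_2|$ on $\RR^2$, (\ref{eq:hankel}) gives $\|p_{H_1}\|=\|p_{H_2}\|$.

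The polynomial $2^{1-k/2}\,T_k(|x|/\sqrt2)\,G$ has leading part $H_2$. Therefore
$$
\|p_{H_2}\|\leq C\,2^{-k/2}\,2^{m/2}.
$$

For a lower bound, let $z_0=0.45\,(1,-i)$, and let $z\in\CC^2$ satisfy $|z-z_0|\leq0.02$. The ellipse $ze^{i\theta}+\bar ze^{-i\theta}$ lies in $\{|x|\leq0.94\}$. The coefficient of $e^{in\theta}$ in the restriction of $p_{H_1}$ to this ellipse is $H_1(z)$. By (\ref{eq:nik}), $|H_1(z)|\leq Cn\|p_{H_1}\|$.

Every such $z$ has $|z_1+iz_2|\geq0.8$. The ball of radius $2$ about $z_0$ contains the unit ball, so by Bernstein's growth lemma some such $z$ has $|G(z)|\geq100^{-m}$. Combining the estimates,
$$
(0.8\sqrt2)^{\,n-m}\leq Cn\,(100\sqrt2)^m .
$$
As $0.8\sqrt2>1$, it follows that $m$, and hence $r$, is at least a positive constant times $n$ when $n$ is large.
\end{proof}

\begin{remark}\rm
The order $n$ of the excess in Theorem \ref{thm:gauss} cannot be improved on the square, by \cite{MP}. The constant in Theorem \ref{thm:main} comes from a compactness argument and is not explicit. Theorem \ref{thm:hex} concerns a specially constructed weight and a subsequence of degrees. We do not know whether its conclusion holds for $w=1$ on the square or on a hexagon.
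\end{remark}

\end{document}
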